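\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\free}{{\mathbb F}^{+}_{d}}
\newcommand{\ball}{{\mathfrak B}_{d}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\mult}{{\rm mult}}

\begin{document}

\title[nc Szeg\H{o} projections]{Noncommutative Szeg\H{o} projections and $H^{p}$ spaces}
\author{Claude}
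\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorem of M.~Riesz, that the Szeg\H{o} kernel defines a bounded projection on $L^{p}$, underlies much of classical function theory. For free noncommutative functions the Szeg\H{o} kernel has a well developed Hilbert-space theory, and free probability supplies boundary values and $L^{p}$-norms. We prove the Riesz theorem in this setting: the noncommutative Szeg\H{o} projection is completely bounded on $L^{p}$ for $1<p<\infty$, with a bound independent of the number of variables. In particular, the indicator function of the free monoid is an $L^{p}$ Fourier multiplier on the free group. The resulting spaces $H^{p}$ of noncommutative functions satisfy the classical duality and interpolation theorems. For $1<p\le 2$ their multipliers are exactly the bounded noncommutative functions on the row ball.
\end{abstract}

\maketitle

\tableofcontents

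\section{Introduction}  \label{S:Intro}

This paper carries the $L^{p}$-theory of the Szeg\H{o} kernel over to free noncommutative (nc) function theory, starting from the theory of nc reproducing kernel Hilbert spaces of Ball, Marx and Vinnikov \cite{BMV}.

Let us recall the classical picture. The Szeg\H{o} kernel $(1-z\overline{w})^{-1}$ is the reproducing kernel of the Hardy space $H^{2}$. Integration against it over the circle gives the orthogonal projection $P_{+}$ of $L^{2}$ onto $H^{2}$. Three facts, valid for $1<p<\infty$, take the kernel beyond Hilbert space:
\begin{itemize}
\item The \textbf{Szeg\H{o} projection} $P_{+}$ is bounded on $L^{p}$ (M.~Riesz \cite{Riesz}).
\item The spaces $H^{p}$ form an interpolation scale, and the dual of $H^{p}$ is $H^{p'}$, where $1/p+1/p'=1$.
\item The space $H^{p}$ has the same multipliers as $H^{2}$.
\end{itemize}
With several commuting variables the first fact deteriorates. On the torus ${\mathbb T}^{d}$ the norm of $P_{+}$ is $(\sin \pi/p)^{-d}$ (see \cite{HV} for $d=1$). For Gaussian measure the projection onto the holomorphic functions is unbounded whenever $p\ne2$ \cite{JPR}.

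The free counterpart of $H^{2}$ is the space $H^{2}_{d}$ of square-summable power series in $d$ noncommuting variables. It is the basic example of an nc reproducing kernel Hilbert space, and much of classical $H^{2}$-theory has been extended to it (see e.g.\ \cite{Popescu, DP, BMV, JMS}). Its norm is again a boundary integral. One evaluates a polynomial at independent Haar distributed $n\times n$ unitary matrices, integrates, and lets $n\to\infty$; see Voiculescu \cite{Voiculescu} and Popa-Vinnikov \cite{PV}. Gaussian matrices give the same norm, and lead to the free Segal-Bargmann space of Biane \cite{Biane}. In the limit the boundary is a von Neumann algebra with a trace, generated by free Haar unitaries or by free circular elements. Thus the spaces $L^{p}$ and $H^{p}$ and the projection $P_{+}$ all make sense. In the Haar case $P_{+}$ takes a Fourier series on the free group and deletes every reduced word in which the inverse of a generator occurs.

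Several kinds of $L^{p}$-estimates are available in these algebras. For holomorphic elements there are the strong hypercontractivity theorem of Kemp \cite{Kemp} and the strong Haagerup inequalities of Kemp-Speicher \cite{KS} and de la Salle \cite{dlS}. The Khintchine and Rosenthal inequalities of \cite{RX, JPX} control words of a fixed length, with constants which grow with the length. The Riesz theorem holds for finite maximal subdiagonal algebras \cite{MW, Ran}, and hence for the positive cone of an ordered group. This does not cover the free monoid, since for $d\ge2$ most words are neither positive nor negative. The work closest to ours is that of Mei and Ricard \cite{MR}, who found a noncommutative form of Cotlar's identity \cite{Cotlar} and used it to bound multipliers depending on the first letter of a word. Their method has been extended to multipliers depending on a fixed number of initial blocks \cite{MRX} and to groups acting on tree-like structures \cite{GPX}. The symbol of $P_{+}$, in contrast, depends on all the letters of an arbitrarily long word. To our knowledge, for $d\ge2$ its boundedness was not known for any $p\ne 2$.

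Here we establish free versions of all three classical facts, for both boundaries. The main result (Theorem \ref{T:main} below) says that $P_{+}$ is completely bounded on $L^{p}$ for $1<p<\infty$, with a constant independent of $d$. It also says that, for every multiplier $S$ of the nc Szeg\H{o} kernel, the adjoint $M_{S}^{*}$ is completely bounded on $L^{p}$ for $2\le p<\infty$. This holds even though the boundary value of $S$ may be an unbounded operator.

Both statements are proved by Cotlar's device of passing from $p$ to $2p$. The statement on multipliers comes first. It rests on an identity, modelled on the one in \cite{MR}, which holds for the deletion of an arbitrary prefix and an arbitrary suffix and can therefore be summed against the Taylor coefficients of $S$. When $S$ is inner, the result lets us split a product $x^{*}y$ into bounded pieces according to the part of the words that cancels. An estimate for $P_{+}$ on $L^{2p}$ then reduces to an estimate on $L^{p}$ for a more complicated projection. The induction closes on the class of projections onto the words avoiding a given scattered pattern.

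Section \ref{S:prelim} sets up notation. Section \ref{S:Lp} contains the main result and its consequences for Fourier multipliers, second quantization and matrix balls. In Section \ref{S:Hp} we realize $H^{p}$ as a space of nc functions on the row ball, prove the duality and interpolation theorems, and characterize the multipliers of $H^{p}$ for $1<p\le2$.

\section{The nc Hardy space and its boundaries}  \label{S:prelim}

\subsection{The nc Szeg\H{o} kernel}

Let $\free$ be the set of words in the letters $1,\dots,d$. The \textbf{row ball} $\ball$ consists of the $d$-tuples $Z$ of square matrices, of arbitrary common size, with $\|Z\|:=\|\sum_{j}Z_{j}Z_{j}^{*}\|^{1/2}<1$. The \textbf{nc Szeg\H{o} kernel} is the completely positive (cp) nc kernel
$$
K(Z,W)(X)=\sum_{\alpha\in\free}Z^{\alpha}X(W^{\alpha})^{*}\qquad (Z,W\in\ball).
$$
Its reproducing kernel Hilbert space, in the sense of \cite[Theorem 3.1]{BMV}, is the space $H^{2}_{d}$ of series $f=\sum f_{\alpha}z^{\alpha}$ with $\|f\|_{2}^{2}=\sum|f_{\alpha}|^{2}<\infty$. The kernel elements $K_{W,v,y}=\sum_{\alpha}\langle y,W^{\alpha}v\rangle z^{\alpha}$ satisfy $\langle f,K_{W,v,y}\rangle=\langle f(W)v,y\rangle$.

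A series $S=\sum S_{\alpha}z^{\alpha}$ with coefficients in $\bbC^{m\times n}$ is a \textbf{multiplier} if $M_{S}\colon f\mapsto Sf$ is bounded from $(H^{2}_{d})^{n}$ to $(H^{2}_{d})^{m}$. We set $\|S\|_{\mult}=\|M_{S}\|$. This equals the supremum of $\|S(Z)\|$ over $\ball$ \cite{Popescu, SSS}. In particular, it does not change if $S$ is regarded as a series in more variables. We write $H^{\infty}(\ball)$ for the algebra of scalar multipliers.

\subsection{Noncommutative $L^{p}$-spaces}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$. For a rectangular matrix $x$ over $\cM$ set
$$
\|x\|_{p}=\big(({\rm Tr}\otimes\tau)\big((x^{*}x)^{p/2}\big)\big)^{1/p},
$$
so that $\|x^{*}\|_{p}=\|x\|_{p}$ and $\|x\|_{2p}^{2}=\|x^{*}x\|_{p}=\|xx^{*}\|_{p}$. Let $L^{p}=L^{p}(\cM)$ be the completion of $\cM$ in this norm. We use without comment H\"older's inequality, the duality of $L^{p}$ and $L^{p'}$, the contractivity of trace-preserving conditional expectations, and the fact that these spaces interpolate as in the commutative case \cite{PX}. The \textbf{completely bounded (cb) norm} of a map on $L^{p}$ is the supremum of the norms of its entrywise actions on matrices.

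\subsection{The circular and Haar boundaries}

Let $\Sigma=\{1,\dots,d,\bar1,\dots,\bar d\}$, with the involution $\sigma\mapsto\bar\sigma$. For a word $w=\sigma_{1}\cdots\sigma_{n}$ in this alphabet set $\bar w=\bar\sigma_{n}\cdots\bar\sigma_{1}$ and $|w|=n$. Juxtaposition of words means concatenation, with no cancellation.

Let $\cE=\bbC^{\Sigma}$ and let $\cF=\bigoplus_{n\ge0}\cE^{\otimes n}$ be the Fock space. It has an orthonormal basis $\{e_{w}\}$ indexed by words, whose linear span we denote by $\cF_{0}$. We identify $\cF$ with $H^{2}_{2d}$ by $e_{w}=z^{w}$, so that multiplication of series becomes $\otimes$, and $H^{2}_{d}$ becomes the closed span of the words without bars. The rule $e_{w}^{*}=e_{\bar w}$ defines a conjugate-linear isometry of $\cF$ which reverses tensor products. For $\omega\in\cF_{0}$ let $D_{\omega}$ be the adjoint of $\xi\mapsto\omega\otimes\xi$. Thus $D_{w}:=D_{e_{w}}$ deletes the prefix $w$, and annihilates words without this prefix. Similarly $D'_{v}\xi:=(D_{v}\xi^{*})^{*}$ deletes the suffix $\bar v$. The operators $D_{w}$ and $D'_{v}$ commute.

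We treat two algebras $(\cM,\tau)$ simultaneously, each generated by a tuple $\zeta=(\zeta_{1},\dots,\zeta_{d})$.
\begin{itemize}
\item The \textbf{circular boundary}. Here $\zeta_{j}=D_{j}^{*}+D_{\bar j}$ acts on $\cF$, and $\tau$ is the vector state of $e_{\emptyset}$. The map $x\mapsto xe_{\emptyset}$ identifies $L^{2}$ with $\cF$. We call every word \textbf{admissible}.
\item The \textbf{Haar boundary}. Here $\cM$ is the von Neumann algebra of the free group $\bbF_{d}$, with generators $\zeta_{j}$ and canonical trace $\tau$. We call a word \textbf{admissible} if it is reduced, i.e., has no two consecutive letters $\sigma\bar\sigma$. Reading $\bar j$ as $\zeta_{j}^{-1}$, we identify $L^{2}$ with the closed span in $\cF$ of the admissible words.
\end{itemize}
In both cases let $R$ be the orthogonal projection of $\cF$ onto $L^{2}$, and let $\cP=R\cF_{0}$. Then $\cP$ is the $*$-algebra generated by $\zeta$, with the involution introduced above. It is dense in $L^{p}$ for $p<\infty$ and is invariant under all $D_{w}$ and $D'_{v}$. The product of $\cM$, which we write without a symbol, is given for admissible $g,h$ by
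\begin{equation}  \label{product}
e_{g}e_{h}=R\sum_{g=ar,\ h=\bar rb}e_{ab}.
\end{equation}
In the circular case this is the Wick formula (see e.g.\ \cite[Section 5.3]{BS}). In the Haar case only the term with maximal $r$ survives. An equivalent form of \eqref{product} is
\begin{equation}  \label{product'}
x^{*}y=R\sum_{r}(D_{r}x)^{*}\otimes D_{r}y\qquad(x,y\in\cP),
\end{equation}
where $r$ runs over all words.

By \eqref{product} we have $\zeta^{\alpha}=e_{\alpha}$ for $\alpha\in\free$. Hence $H^{2}_{d}$ is the closure in $L^{2}$ of the \textbf{analytic polynomials} $q(\zeta)$. The \textbf{nc Szeg\H{o} projection} $P_{+}$ is the orthogonal projection of $L^{2}$ onto $H^{2}_{d}$.

\section{Multipliers and Szeg\H{o} projections on $L^{p}$}  \label{S:Lp}

\subsection{Main result}

A \textbf{pattern} of length $k$ is a sequence $\pi=(\cA_{1},\dots,\cA_{k})$ of subspaces of $\cE$. In the Haar case we require that each $\cA_{i}$ be spanned by some of the vectors $e_{\sigma}$. An elementary tensor $h_{1}\otimes\cdots\otimes h_{n}$ \textbf{contains} $\pi$ if $h_{n_{i}}\in\cA_{i}$ for some indices $n_{1}<\dots<n_{k}$. These tensors span a graded two-sided ideal $\cI(\pi)$ of $(\cF_{0},\otimes)$; for the empty pattern it is $\cF_{0}$. Let $Q_{\pi}$ be the orthogonal projection of $\cF$ onto $\cI(\pi)^{\perp}$. It preserves degrees and commutes with $R$, so it acts on $\cP$ and on $L^{2}$. Note that
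\begin{equation}  \label{P=Q}
P_{+}=Q_{\pi}|_{L^{2}}\quad\text{for}\quad\pi=\big({\rm span}\{e_{\bar1},\dots,e_{\bar d}\}\big).
\end{equation}

For $1<p<\infty$ put $p_{*}=\max\{p,p'\}$ and $C_{p}=p_{*}^{\,8\log_{2}p_{*}}$.

\begin{theorem}  \label{T:main}
Let $(\cM,\tau)$ be the circular or the Haar boundary in $d\ge1$ variables.
\begin{enumerate}
\item Let $2\le p<\infty$ and let $S$ be an $m\times n$ multiplier of $\cF=H^{2}_{2d}$. For every matrix $x$ over $L^{p}$ with $m$ rows,
$$
\|M_{S}^{*}x\|_{p}\le p^{3}\,\|S\|_{\mult}\,\|x\|_{p}.
$$
\item Let $1<p<\infty$ and let $\pi$ be a pattern of length $k\ge1$. Then $Q_{\pi}$ has cb norm at most $(kp_{*}^{8})^{\log_{2}p_{*}}$ on $L^{p}$.
\item For $1<p<\infty$ the nc Szeg\H{o} projection $P_{+}$ has cb norm at most $C_{p}$ on $L^{p}$.
\end{enumerate}
\end{theorem}

By \eqref{P=Q}, statement (3) is a special case of (2). We prove (1) and then use it to prove (2). The first step is the following identity. For prefixes and suffixes of one letter it is essentially the Cotlar identity of \cite{MR}.

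\begin{lemma}  \label{L:Cotlar}
For all words $w,v$ and all $x,y\in\cP$, the element
\begin{equation}  \label{Cotlar}
D_{w}(x)D'_{v}(y)+D_{w}D'_{v}(xy)-D_{w}\big(xD'_{v}(y)\big)-D'_{v}\big(D_{w}(x)y\big)
\end{equation}
is a scalar multiple of $1$. In the circular case it is zero.
\end{lemma}

\begin{proof}
We may assume that $w$ and $v$ are admissible, since otherwise all four terms vanish, and that $x=e_{g}$ and $y=e_{h}$. By \eqref{product}, each of the four terms is a sum over the factorizations $g=ar$, $h=\bar rb$ for which $ab=wu\bar v$ with some word $u$. Such a factorization contributes either $e_{u}$ or $0$. It contributes $e_{u}$
\begin{itemize}
\item to the first term exactly when $|w|\le|a|$, $|v|\le|b|$ and $u$ is admissible;
\item to the second exactly when $wu\bar v$ is admissible;
\item to the third exactly when $|v|\le|b|$ and $wu$ is admissible;
\item to the fourth exactly when $|w|\le|a|$ and $u\bar v$ is admissible.
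\end{itemize}
Suppose that $ab$ is admissible. Then all four admissibility conditions hold. Since $|w|+|v|\le|a|+|b|$, at least one of the two inequalities holds as well, and the contributions to \eqref{Cotlar} cancel. This settles the circular case.

Suppose that $ab$ is not admissible. Then it has exactly one pair $\sigma\bar\sigma$, formed by the last letter of $a$ and the first letter of $b$. This pair lies inside neither $w$ nor $\bar v$, so $|w|\le|a|$ and $|v|\le|b|$. If both inequalities are strict, the pair lies inside $u$ and there is no contribution. If $|w|=|a|$ and $|v|<|b|$, only the first and fourth terms receive a contribution, and these cancel. The case $|w|<|a|$, $|v|=|b|$ is symmetric. If both are equalities, then $u$ is empty and $e_{u}=1$.
\end{proof}

\begin{proof}[Proof of statement (1)]
Let $\delta_{p}\in[1,\infty]$ be the least constant such that $\|M_{S}^{*}x\|_{p}\le\delta_{p}\|x\|_{p}$ for all multipliers $S$, of any size, with $\|S\|_{\mult}\le1$, and all matrices $x$ over $\cP$ with the appropriate number of rows. Applying $M_{S}^{*}$ column by column shows that $\delta_{2}=1$. We claim that
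\begin{equation}  \label{delta}
\delta_{2p}\le6\,\delta_{p}\qquad(p\ge2).
\end{equation}
Given \eqref{delta}, we have $\delta_{2^{j}}\le6^{j-1}$. Interpolation then gives $\delta_{p}\le6^{j-1}\le p^{3}$ for $2\le 2^{j-1}\le p\le2^{j}$, and (1) follows by density.

To prove \eqref{delta}, assume that $\delta_{p}<\infty$, and fix $S$ and $x$ as above with $\|x\|_{2p}=1$. For matrices $y$ over $\cP$ write
$$
T(y)=M_{S}^{*}y=\sum_{w}S_{w}^{*}D_{w}(y),\qquad T'(y)=T(y^{*})^{*}=\sum_{v}D'_{v}(y)S_{v}.
$$
These sums are finite, and both maps have norm at most $\delta_{p}$ for $\|\cdot\|_{p}$. Put $Y=T(x)$ and $t=\|Y\|_{2p}<\infty$. Let $E$ apply $\tau$ to each entry of a matrix. Apply Lemma \ref{L:Cotlar} to the entries of $x$ and $x^{*}$, multiply by $S_{w}^{*}$ on the left and by $S_{v}$ on the right, and sum over $w$ and $v$. The result is
\begin{equation}  \label{YY*}
YY^{*}=E(YY^{*})+(I-E)\big[\,T(xY^{*})+T'(Yx^{*})-TT'(xx^{*})\,\big].
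\end{equation}
The bracket has $L^{p}$-norm at most $2\delta_{p}t+\delta_{p}^{2}$. In the circular case $YY^{*}$ is equal to the bracket.

In the Haar case we also have to estimate $E(YY^{*})$. Write $x=\sum x_{g}e_{g}$ and $Y=\sum Y_{s}e_{s}$ with scalar matrix coefficients. Then $E(YY^{*})={\mathbf Y}{\mathbf Y}^{*}$, where ${\mathbf Y}$ is the block row $[Y_{s}]_{s}$. The linear map $x\mapsto{\mathbf Y}$ is contractive from $\|\cdot\|_{2}$ to the Hilbert-Schmidt norm. We show that it has norm at most $2$ for the operator norms.

We have ${\mathbf Y}={\mathbf S}^{*}{\mathbf X}$, where ${\mathbf S}$ is the block column $[S_{w}]_{w}$, and ${\mathbf X}$ has $(w,s)$ entry $x_{ws}$ if $ws$ is reduced and $0$ otherwise. Here $w$ and $s$ run over the reduced words. Applying $M_{S}$ to constants shows that $\|{\mathbf S}\|\le1$. Let $w\cdot s$ denote the product in $\bbF_{d}$. Up to a permutation of the columns, $[x_{w\cdot s}]_{w,s}$ is the matrix of $x$ in the regular representation, so its norm is $\|x\|$. We get ${\mathbf X}$ from it by deleting, for each $\sigma\in\Sigma$, the block in which $w$ ends with $\sigma$ and $s$ begins with $\bar\sigma$. These blocks occupy disjoint sets of rows and disjoint sets of columns. Hence $\|{\mathbf Y}\|\le\|{\mathbf X}\|\le2\|x\|$. By interpolation the Schatten norm $\|{\mathbf Y}\|_{2p}$ is at most $2\|x\|_{2p}=2$, and so $\|E(YY^{*})\|_{p}\le4$.

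In both cases we arrive at $t^{2}\le4+4\delta_{p}t+2\delta_{p}^{2}$. As $\delta_{p}\ge1$, this forces $t\le6\delta_{p}$, which is \eqref{delta}.
\end{proof}

We next use (1) to cut the sum \eqref{product'} into pieces. For a graded subspace $\cV$ of $\cF_{0}$ define
$$
G_{\cV}(x,y)=R\sum_{\omega}(D_{\omega}x)^{*}\otimes D_{\omega}y\qquad(x,y\in\cP),
$$
where $\omega$ runs over an orthonormal basis of $\cV$ consisting of homogeneous tensors. The sum is finite. It does not depend on the basis, because the first factor is linear in $\omega$ and the second is conjugate-linear. Hence $G_{\cV}$ is additive over orthogonal sums, and $G_{\cF_{0}}(x,y)=x^{*}y$. We extend $G_{\cV}$ to matrices by $G_{\cV}(x,y)_{ij}=\sum_{l}G_{\cV}(x_{li},y_{lj})$.

\begin{lemma}  \label{L:ideal}
Let $\cV$ be a graded subspace with $\cV\otimes\cE\subset\cV$, and let $1\le p<\infty$. For all matrices $x,y$ over $\cP$ with the same number of rows,
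$$
\|G_{\cV}(x,y)\|_{p}\le\delta_{2p}^{2}\,\|x\|_{2p}\,\|y\|_{2p}.
$$
\end{lemma}

\begin{proof}
Let $\{\theta_{\nu}\}$ be a homogeneous orthonormal basis of $\cV\ominus(\cV\otimes\cE)$. By induction on the degree, the tensors $\theta_{\nu}\otimes e_{r}$, with $r$ an arbitrary word, form an orthonormal basis of $\cV$. (This is the graded case of the nc Beurling theorem; see \cite{DP}.) Since $D_{\theta_{\nu}\otimes e_{r}}=D_{r}D_{\theta_{\nu}}$, formula \eqref{product'} gives
$$
G_{\cV}(x,y)=\sum_{\nu}(D_{\theta_{\nu}}x)^{*}(D_{\theta_{\nu}}y)=(M_{\Theta}^{*}x)^{*}(M_{\Theta}^{*}y).
$$
Here $\Theta$ is the block row $[\theta_{\nu}I]_{\nu}$, formed from the finitely many $\theta_{\nu}$ whose degree is small enough to contribute. As $M_{\Theta}$ is an isometry, the lemma follows from H\"older's inequality and the definition of $\delta_{2p}$.
\end{proof}

For a pattern $\pi=(\cA_{1},\dots,\cA_{k})$ write $\pi_{\le i}=(\cA_{1},\dots,\cA_{i})$ and $\pi_{>i}=(\cA_{i+1},\dots,\cA_{k})$. The \textbf{double} of $\pi$ is the pattern
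$$
\widehat\pi=(\cA_{k}^{*},\dots,\cA_{1}^{*},\cA_{1},\dots,\cA_{k}),\qquad\cA^{*}:=\{h^{*}\colon h\in\cA\}.
$$

\begin{lemma}  \label{L:pattern}
Let $\pi$ be a pattern of length $k\ge1$, let $a,b\in\cF_{0}$, and let $\omega\in\cF_{0}$ be homogeneous.
\begin{enumerate}
\item[(a)] If $0\le i\le k$, $\omega\in\cI(\pi_{\le i})$ and $a\perp\cI(\pi)$, then $D_{\omega}a\perp\cI(\pi_{>i})$.
\item[(b)] If $0\le i<k$, $\omega\perp\cI(\pi_{\le i+1})$ and $a\in\cI(\pi)$, then $D_{\omega}a\in\cI(\pi_{>i})$.
\item[(c)] If $a,b\in\cI(\pi)$, then $a^{*}\otimes b\in\cI(\widehat\pi)$.
\item[(d)] If $a,b\perp\cI(\pi)$, then $a^{*}\otimes b\perp\cI(\widehat\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (a) holds because $\omega\otimes\cI(\pi_{>i})\subset\cI(\pi)$, and (c) is immediate.

For (b) we may take $a$ to be an elementary tensor containing $\pi$, of degree at least that of $\omega$. Cut it as $a=a'\otimes a''$ with $\deg a'=\deg\omega$, so that $D_{\omega}a=\langle a',\omega\rangle a''$. If the position $n_{i+1}$ lies in $a'$, then $a'\in\cI(\pi_{\le i+1})$ and $D_{\omega}a=0$. Otherwise $a''\in\cI(\pi_{>i})$.

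For (d) we may take $a$ and $b$ homogeneous. Let $\eta$ be an elementary tensor containing $\widehat\pi$, of the same degree as $a^{*}\otimes b$. Cut it as $\eta'\otimes\eta''$ with $\deg\eta'=\deg a$. Either the first $k$ positions of the pattern lie in $\eta'$, or the last $k$ lie in $\eta''$. In the first case $(\eta')^{*}\in\cI(\pi)$, so $\eta'\perp a^{*}$. In the second case $\eta''\in\cI(\pi)$, so $\eta''\perp b$. Either way $\eta\perp a^{*}\otimes b$.
\end{proof}

\begin{proof}[Proof of statement (2)]
Let $\kappa(k,p)\in[1,\infty]$ be the supremum of the cb norms of $Q_{\pi}$ on $(\cP,\|\cdot\|_{p})$ over all patterns of length at most $k$. Then $\kappa(k,2)=1$. We claim that
\begin{equation}  \label{kappa}
\kappa(k,2p)\le6k\,\delta_{2p}^{2}\,\kappa(2k,p)\qquad(p\ge2).
\end{equation}
The right side increases with $k$, so it suffices to consider a pattern $\pi$ of length exactly $k$. Put $\cV_{i}=\cI(\pi_{\le i})$, so that $\cF_{0}=\cV_{0}\supset\cV_{1}\supset\dots\supset\cV_{k}=\cI(\pi)$. For $0\le i<k$ let $\mu_{i}$ be the double of $\pi_{>i}$, and set
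$$
B_{i}=G_{\cV_{i}\ominus\cV_{i+1}}=G_{\cV_{i}}-G_{\cV_{i+1}}.
$$
By Lemma \ref{L:ideal}, $\|B_{i}(x,y)\|_{p}\le2\delta_{2p}^{2}\|x\|_{2p}\|y\|_{2p}$ for all $x,y$.

Now fix a matrix $x$ over $\cP$ with $\|x\|_{2p}=1$, and let $y=Q_{\pi}x$. The entries of $y$ are orthogonal to $\cI(\pi)$, and those of $x-y$ belong to $\cI(\pi)$. Part (a) of Lemma \ref{L:pattern} with $i=k$ gives $G_{\cV_{k}}(y,y)=0$, whence $y^{*}y=\sum_{i<k}B_{i}(y,y)$. Recall that $Q_{\mu_{i}}$ commutes with $R$. Parts (a) and (b) for $\pi$, followed by parts (d) and (c) for $\pi_{>i}$, give respectively
$$
Q_{\mu_{i}}B_{i}(y,y)=B_{i}(y,y),\qquad Q_{\mu_{i}}B_{i}(x-y,x-y)=0.
$$
Expand the second relation by sesquilinearity, insert the first, and sum over $i$. We obtain
\begin{equation}  \label{key}
y^{*}y=\sum_{i=0}^{k-1}Q_{\mu_{i}}\big[\,B_{i}(x,y)+B_{i}(y,x)-B_{i}(x,x)\,\big].
\end{equation}
Each $\mu_{i}$ has length at most $2k$. Hence the finite number $t=\|y\|_{2p}$ satisfies $t^{2}\le C(2t+1)$ with $C=2k\,\delta_{2p}^{2}\,\kappa(2k,p)\ge1$. It follows that $t\le3C$, which is \eqref{kappa}.

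Let $j\ge2$. Iterating \eqref{kappa} and using $\delta_{2^{i}}\le6^{i-1}$, we get
$$
\kappa(k,2^{j})\le\prod_{l=0}^{j-2}6\cdot2^{l}k\cdot36^{\,j-l-1}\le(6k\cdot36^{\,j-1})^{j-1}\le(k\,2^{8(j-1)})^{j-1}.
$$
For $2^{j-1}\le p\le2^{j}$, interpolation with $L^{2}$ now gives $\kappa(k,p)\le(kp^{8})^{\log_{2}p}$. Since $Q_{\pi}$ is selfadjoint, the range $1<p<2$ follows by duality. This completes the proof of Theorem \ref{T:main}.
\end{proof}

\begin{remark}
In the Haar case the restriction of $P_{+}$ to functions of $\zeta_{1}$ is the classical Riesz projection. So the range $1<p<\infty$ cannot be enlarged, and the best constant grows at least like $p_{*}$. We have not determined its true order of growth.
\end{remark}

\subsection{Special cases and examples}

\subsubsection{Fourier multipliers on free groups}
Following Simon \cite{Simon}, call a subset of $\bbF_{d}$ \textbf{piecewise testable} if it is a finite Boolean combination of sets of the form
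$$
\{g\colon\text{the reduced word of $g$ has $\sigma_{1},\dots,\sigma_{k}$ as a subsequence}\}.
$$
Examples are $\free$, the set of words with at most $m$ inverse letters, and the set of words with at most $m$ changes of sign.

\begin{corollary}
The indicator function of every piecewise testable subset of $\bbF_{d}$ is a completely bounded Fourier multiplier on $L^{p}$ for $1<p<\infty$.
\end{corollary}

\begin{proof}
The multiplier of the displayed set is $I-Q_{\pi}$ with $\cA_{i}=\bbC e_{\sigma_{i}}$, and completely bounded multipliers form a unital algebra.
\end{proof}

Since the constants do not depend on $d$, the Riesz theorem holds for $\bbF_{\infty}$ too. The dependence on $k$ cannot be removed in general. Indeed, if every $\cA_{i}$ equals $\cE$, then $Q_{\pi}$ is the partial sum over the ball of radius $k-1$, and for $d\ge2$ and $p>3$ these partial sums are not uniformly bounded \cite{BF}.

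Statement (1) also yields a square function estimate. Let $\cW$ be any set of reduced words, none of which is a prefix of another. For $x\in\cP$ let $x_{[w]}=e_{w}D_{w}(x)$ be the part of $x$ supported on the words beginning with $w$. Any finite row of distinct monomials $z^{w}$ with $w\in\cW$ is an isometric multiplier. Therefore
$$
\Big\|\Big(\sum_{w\in\cW}x_{[w]}^{*}x_{[w]}\Big)^{1/2}\Big\|_{p}\le p^{3}\|x\|_{p}\qquad(2\le p<\infty),
$$
with no restriction on the lengths of the words in $\cW$.

\subsubsection{Second quantization}
Consider the circular boundary. A contraction $A$ on $\cE$ which commutes with the involution induces a completely positive map $\cF(A)=\bigoplus_{n}A^{\otimes n}$, which is contractive on every $L^{p}$. For positive $A$ this reality condition can be dropped at the cost of a constant.

\begin{corollary}  \label{C:second}
If $0\le A\le I$ on $\cE$, then $\cF(A)$ has cb norm at most $C_{p}$ on $L^{p}$ for $1<p<\infty$.
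\end{corollary}

\begin{proof}
If $A$ is the projection onto a subspace $\cG$, then $\cF(A)=Q_{\pi}$ with $\pi=(\cG^{\perp})$. In general $A$ is the compression to $\cE\oplus0$ of the projection
$$
\widetilde A=\begin{bmatrix}A&(A-A^{2})^{1/2}\\(A-A^{2})^{1/2}&I-A\end{bmatrix}
$$
on $\cE\oplus\cE$. So $\cF(A)$ is the restriction of $\cF(\widetilde A)$, acting on the circular boundary in $2d$ variables, followed by the conditional expectation onto $\cM$.
\end{proof}

For example, let $\square$ multiply $e_{w}$ by the number of barred letters in $w$. This is the free analogue of the operator $\bar\partial^{*}\bar\partial$. By Corollary \ref{C:second}, the operators $e^{-t\square}-P_{+}$, $t\ge0$, are uniformly bounded on each $L^{p}$ with $1<p<\infty$. On $L^{2}$ their norm is $e^{-t}$, so by interpolation they decay exponentially on each such $L^{p}$. From $x-P_{+}x=\int_{0}^{\infty}(e^{-t\square}-P_{+})\square x\,dt$ we obtain
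$$
\|x-P_{+}x\|_{p}\le C'_{p}\,\|\square x\|_{p}\qquad(x\in\cP),
$$
with $C'_{p}$ depending only on $p$.

\subsubsection{Matrix balls}
Let $\cN$ be the tracial free product of $\bbC^{m\times m}$, with matrix units $E_{ij}$, and the algebra generated by a Haar unitary $u$. The elements $u_{ij}=E_{1i}uE_{j1}$ of $E_{11}\cN E_{11}$ are the large $n$ limits of the $n\times n$ blocks of a Haar unitary of size $mn$. Those with $i\le l$ describe the distinguished boundary of the nc ball of $l\times m$ matrices, where $l\le m$; compare \cite{Voiculescu, PV}. The case $l=1$ is the row ball.

\begin{corollary}
In the von Neumann algebra generated by $\{u_{ij}\colon i\le l,\ j\le m\}$, the orthogonal projection onto the closure of the polynomials in these generators is completely bounded on $L^{p}$ for $1<p<\infty$.
\end{corollary}

\begin{proof}
Let $v_{\beta}$, $\beta\in({\mathbb Z}/m{\mathbb Z})^{2}$, be the Weyl unitaries. They form an orthonormal basis of $\bbC^{m\times m}$ and a group modulo scalars. By freeness, the elements $u_{\beta}=v_{\beta}uv_{\beta}^{*}$ are free Haar unitaries, generating a copy $\cM$ of the Haar boundary in $m^{2}$ variables, and the elements $e_{g}v_{\beta}$ are orthonormal. Conjugation by any $v_{\beta}$ permutes the generators of $\cM$. Hence the $e_{g}v_{\beta}$ form a basis of $L^{2}(\cN)$, and those with $g$ positive span the algebra generated by $\bbC^{m\times m}$ and $u$. The orthogonal projection onto the closure of this algebra is
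$$
\Pi x=\sum_{\beta}P_{+}\big(E_{\cM}(xv_{\beta}^{*})\big)v_{\beta},
$$
where $E_{\cM}$ is the conditional expectation. It is completely bounded by Theorem \ref{T:main}.

As $\Pi$ is a $\bbC^{m\times m}$-bimodule map, it restricts on $E_{11}\cN E_{11}$ to the projection onto the closure of the polynomials in all the $u_{ij}$. Moreover, $\Pi$ commutes with the automorphisms which fix $\bbC^{m\times m}$ and send $u$ to $(I_{l}\oplus\lambda I_{m-l})u$, where $|\lambda|=1$. These fix $u_{ij}$ for $i\le l$ and multiply it by $\lambda$ for $i>l$. Averaging over $\lambda$ shows that $\Pi$ maps the algebra in the statement into the closure of the polynomials in its generators. So $\Pi$ restricts to the required projection.
\end{proof}

\section{The spaces $H^{p}$ of nc functions}  \label{S:Hp}

\subsection{Duality and interpolation}

Fix one of the two boundaries. For $1<p<\infty$ let $H^{p}_{d}$ be the closure in $L^{p}$ of the analytic polynomials. By Theorem \ref{T:main}, $H^{p}_{d}=P_{+}L^{p}$.

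We shall use Haagerup's inequality: \emph{if $x\in\cP$ is homogeneous of degree $n$, then $\|x\|\le(n+1)\|x\|_{2}$.} See \cite{Haagerup} for the Haar case and \cite[Section 5.3]{BS} for the circular case. The \textbf{Szeg\H{o} transform} of $x\in L^{1}$ is the series
$$
\widehat x=\sum_{\alpha\in\free}\tau\big((\zeta^{\alpha})^{*}x\big)z^{\alpha}.
$$
Its part $\widehat x_{n}$ of degree $n$ satisfies $\|\widehat x_{n}\|_{2}^{2}=\tau(\widehat x_{n}(\zeta)^{*}x)$, and hence
\begin{equation}  \label{growth}
\|\widehat x_{n}\|_{2}\le(n+1)\|x\|_{1}.
\end{equation}
Since $\|\widehat x_{n}(W)\|\le\|\widehat x_{n}\|_{2}\|W\|^{n}$, the series $\widehat x$ defines an nc function on $\ball$. Haagerup's inequality also shows that $K_{W,v,y}(\zeta)$ converges in the norm of $\cM$. We thus have the reproducing formula
$$
\langle\widehat x(W)v,y\rangle=\tau\big(K_{W,v,y}(\zeta)^{*}x\big),
$$
which exhibits $P_{+}$ as integration against the nc Szeg\H{o} kernel.

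\begin{theorem}  \label{T:Hp}
Let $1<p<\infty$ and let $f$ be a power series with homogeneous parts $f_{n}$. The following are equivalent.
\begin{enumerate}
\item $f=\widehat x$ for some $x\in H^{p}_{d}$.
\item For $0<\rho<1$ the series $f(\rho\zeta)=\sum_{n}\rho^{n}f_{n}(\zeta)$ converges in $L^{p}$, and $\sup_{\rho}\|f(\rho\zeta)\|_{p}<\infty$.
\item The functional $q(\zeta)\mapsto\sum_{\alpha}q_{\alpha}\overline{f_{\alpha}}$ on analytic polynomials extends to a bounded functional $\varphi_{f}$ on $H^{p'}_{d}$.
\item $f=\widehat y$ for some $y\in L^{p}$.
\end{enumerate}
In this case $x$ is the limit in $L^{p}$ of $f(\rho\zeta)$ as $\rho\to1$, and $\|\varphi_{f}\|\le\|x\|_{p}\le C_{p}\|\varphi_{f}\|$.
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2). For $\lambda\in{\mathbb T}$ let $\gamma_{\lambda}$ be the trace-preserving automorphism of $\cM$ with $\gamma_{\lambda}(\zeta_{j})=\lambda\zeta_{j}$. These act as a strongly continuous group of isometries of $L^{p}$. By \eqref{growth} and Haagerup's inequality, $\widehat x(\rho\zeta)$ converges in operator norm and depends continuously on $x$. With $d\lambda$ denoting normalized arc length, the formula
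$$
\widehat x(\rho\zeta)=\int_{\mathbb T}\frac{1-\rho^{2}}{|\lambda-\rho|^{2}}\,\gamma_{\lambda}(x)\,d\lambda
$$
holds for analytic polynomials, and hence for all $x\in H^{p}_{d}$. It gives (2), and it gives $f(\rho\zeta)\to x$.

(2) $\Rightarrow$ (3). Apply H\"older's inequality to $\tau(f(\rho\zeta)^{*}q(\zeta))$ and let $\rho\to1$.

(3) $\Rightarrow$ (4). By the Hahn-Banach theorem $\varphi_{f}=\tau(y^{*}\,\cdot\,)$ for some $y\in L^{p}$ with $\|y\|_{p}=\|\varphi_{f}\|$. Then $\widehat y=f$.

(4) $\Rightarrow$ (1). Take $x=P_{+}y$. The norm estimates are contained in these steps.
\end{proof}

From now on we identify $x\in H^{p}_{d}$ with the nc function $\widehat x$.

\begin{corollary}
For $1<p<\infty$ the dual of $H^{p}_{d}$ is $H^{p'}_{d}$ under the pairing of $H^{2}_{d}$. If $1<p_{0}<p_{1}<\infty$, $0<\theta<1$ and $1/p=(1-\theta)/p_{0}+\theta/p_{1}$, then
$$
[H^{p_{0}}_{d},H^{p_{1}}_{d}]_{\theta}=(H^{p_{0}}_{d},H^{p_{1}}_{d})_{\theta,p}=H^{p}_{d}.
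$$
The constants in these equivalences of norms do not depend on $d$.
\end{corollary}

\begin{proof}
The first statement is the equivalence of (1) and (3) in Theorem \ref{T:Hp}. The second holds because $P_{+}$ is a common bounded projection of the spaces $L^{p_{i}}$ onto the subspaces $H^{p_{i}}_{d}$.
\end{proof}

\begin{remark}  \label{R:Hankel}
In the circular case $H^{4}_{d}$ has a concrete description. For an analytic polynomial $f$, formula \eqref{product'} shows that the coefficient of $e_{\bar ab}$ in $f^{*}f$ is $\sum_{r}\overline{f_{ra}}f_{rb}$, where $a,b\in\free$. Hence $\|f\|_{4}$ is the Schatten $4$-norm of the Hankel matrix $[f_{\alpha\beta}]_{\alpha,\beta\in\free}$.
\end{remark}

\subsection{Characterization of multipliers}

\begin{theorem}  \label{T:mult}
Let $d\ge2$, let $1<p\le2$, and let $S$ be a scalar power series. For either boundary the following are equivalent.
\begin{enumerate}
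\item $Sf\in H^{p}_{d}$ for every $f\in H^{p}_{d}$.
\item $S\in H^{\infty}(\ball)$.
\item $S$ is an nc function on $\ball$ and, for some $C>0$, the kernel
$$
C^{2}K(Z,W)(X)-S(Z)\,K(Z,W)(X)\,S(W)^{*}
$$
is cp.
\end{enumerate}
Moreover, the norm of $M_{S}$ on $H^{p}_{d}$ lies between $(p')^{-3}\|S\|_{\mult}$ and $(p')^{3}\|S\|_{\mult}$.
\end{theorem}

\begin{proof}
The equivalence of (2) and (3) is \cite[Theorem 4.1]{BMV}. Put $q=p'\ge2$.

(2) $\Rightarrow$ (1). Regard $S$ as a multiplier of $\cF$. For an analytic polynomial $f$ and $y\in\cP$, statement (1) of Theorem \ref{T:main} gives
$$
|\langle M_{S}f,y\rangle|=|\langle f,M_{S}^{*}y\rangle|\le q^{3}\|S\|_{\mult}\|f\|_{p}\|y\|_{q}.
$$
Thus $Sf\in H^{2}_{d}\subset H^{p}_{d}$ has $L^{p}$-norm at most $q^{3}\|S\|_{\mult}\|f\|_{p}$. Polynomials are dense and Taylor coefficients are continuous on $H^{p}_{d}$, so (1) follows, with the stated upper bound.

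(1) $\Rightarrow$ (2). By the closed graph theorem $M_{S}$ is bounded on $H^{p}_{d}$, say with norm $N$. Let $F$ be a Fej\'er mean of $S$. Then $M_{F}$ is an average of the operators $\gamma_{\lambda}M_{S}\gamma_{\lambda}^{-1}$, so its norm on $H^{p}_{d}$ is at most $N$. Let $f$ be a polynomial with $\|f\|_{2}=1$. Choose $m$ larger than the degrees of $f$ and $Ff$, and set $\phi=fz_{1}^{m}z_{2}$.

None of the words $\alpha1^{m}2$ with $|\alpha|\le m$ is a prefix of another. Indeed, if $|\alpha|<|\beta|\le m$, then $\beta1^{m}2$ has the letter $1$ in the position where $\alpha1^{m}2$ ends. Consequently, on $H^{2}_{d}$ the operator $M_{\phi}$ is an isometry and $M_{F\phi}$ is $\|Ff\|_{2}$ times an isometry. By the implication already proved, $M_{\phi}$ has norm at most $q^{3}$ on $H^{p}_{d}$. The polynomials $h_{n}=(F\phi)^{n}$ therefore satisfy
$$
\|h_{n}\|_{2}=\|Ff\|_{2}^{n},\qquad\|h_{n}\|_{p}\le(Nq^{3})^{n}.
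$$
The degree of $h_{n}$ is at most $2mn$, so \eqref{growth} gives $\|h_{n}\|_{2}\le(2mn+1)^{2}\|h_{n}\|_{p}$. Taking $n$-th roots and letting $n\to\infty$, we find that $\|Ff\|_{2}\le Nq^{3}$. The Fej\'er means converge to $S$ coefficientwise, so $\|Sf\|_{2}\le Nq^{3}$ by Fatou's lemma. Hence $\|S\|_{\mult}\le Nq^{3}$.
\end{proof}

\begin{remark}
For the circular boundary the ranges of $p$ in Theorem \ref{T:mult} and in statement (1) of Theorem \ref{T:main} are sharp at $p=2$. Remark \ref{R:Hankel} gives $\|\zeta_{1}^{n}\|_{4}^{4}=n+1$, while $\|\zeta_{1}^{n}\|^{2}=(n+1)(1+1/n)^{n}\le e(n+1)$ by \cite{Larsen}. For $2<p\le4$ the inequality $\|x\|_{4}^{4}\le\|x\|_{p}^{p}\|x\|^{4-p}$ then yields
$$
\|\zeta_{1}^{n}\|_{p}^{p}\ge e^{-1}(n+1)^{p/2-1}\longrightarrow\infty,
$$
although $\|z_{1}^{n}\|_{\mult}=1$. By the closed graph theorem, $H^{\infty}(\ball)$ is not even contained in $H^{p}_{d}$ when $p>2$. By duality, the adjoints of these multipliers are not uniformly bounded on $L^{p}$ when $p<2$. We leave open the description of the multipliers of $H^{p}_{d}$ for $p>2$.
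\end{remark}

\begin{thebibliography}{99}

\bibitem{BMV} J.A.~Ball, G.~Marx and V.~Vinnikov, \emph{Noncommutative reproducing kernel Hilbert spaces}, J. Funct. Anal. \textbf{271} (2016), 1844--1920.

\bibitem{Biane} P.~Biane, \emph{Segal-Bargmann transform, functional calculus on matrix spaces and the theory of semi-circular and circular systems}, J. Funct. Anal. \textbf{144} (1997), 232--286.

\bibitem{BS} P.~Biane and R.~Speicher, \emph{Stochastic calculus with respect to free Brownian motion and analysis on Wigner space}, Probab. Theory Related Fields \textbf{112} (1998), 373--409.

\bibitem{BF} M.~Bo\.zejko and G.~Fendler, \emph{A note on certain partial sum operators}, Banach Center Publ. \textbf{73} (2006), 117--125.

\bibitem{Cotlar} M.~Cotlar, \emph{A unified theory of Hilbert transforms and ergodic theorems}, Rev. Mat. Cuyana \textbf{1} (1955), 105--167.

\bibitem{DP} K.R.~Davidson and D.R.~Pitts, \emph{Invariant subspaces and hyper-reflexivity for free semigroup algebras}, Proc. London Math. Soc. \textbf{78} (1999), 401--430.

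\bibitem{GPX} A.~Gonz\'alez-P\'erez, J.~Parcet and R.~Xia, \emph{Noncommutative Cotlar identities for groups acting on tree-like structures}, preprint, 2022.

\bibitem{Haagerup} U.~Haagerup, \emph{An example of a non nuclear $C^{*}$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{HV} B.~Hollenbeck and I.E.~Verbitsky, \emph{Best constants for the Riesz projection}, J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{JPR} S.~Janson, J.~Peetre and R.~Rochberg, \emph{Hankel forms and the Fock space}, Rev. Mat. Iberoamericana \textbf{3} (1987), 61--138.

\bibitem{JPX} M.~Junge, J.~Parcet and Q.~Xu, \emph{Rosenthal type inequalities for free chaos}, Ann. Probab. \textbf{35} (2007), 1374--1437.

\bibitem{JMS} M.T.~Jury, R.T.W.~Martin and E.~Shamovich, \emph{Blaschke-singular-outer factorization of free non-commutative analytic functions}, Adv. Math. \textbf{384} (2021), 107720.

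\bibitem{Kemp} T.~Kemp, \emph{Hypercontractivity in non-commutative holomorphic spaces}, Comm. Math. Phys. \textbf{259} (2005), 615--637.

\bibitem{KS} T.~Kemp and R.~Speicher, \emph{Strong Haagerup inequalities for free $\mathcal R$-diagonal elements}, J. Funct. Anal. \textbf{251} (2007), 141--173.

\bibitem{Larsen} F.~Larsen, \emph{Powers of $R$-diagonal elements}, J. Operator Theory \textbf{47} (2002), 197--212.

\bibitem{MW} M.~Marsalli and G.~West, \emph{Noncommutative $H^{p}$ spaces}, J. Operator Theory \textbf{40} (1998), 339--355.

\bibitem{MR} T.~Mei and \'E.~Ricard, \emph{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem{MRX} T.~Mei, \'E.~Ricard and Q.~Xu, \emph{A H\"ormander-Mikhlin multiplier theory for free groups and amalgamated free products of von Neumann algebras}, Adv. Math. \textbf{403} (2022), 108394.

\bibitem{PX} G.~Pisier and Q.~Xu, \emph{Non-commutative $L^{p}$-spaces}, in: Handbook of the Geometry of Banach Spaces, Vol.~2, North-Holland, 2003, 1459--1517.

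\bibitem{PV} M.~Popa and V.~Vinnikov, \emph{$H^{2}$ spaces of non-commutative functions}, Complex Anal. Oper. Theory \textbf{12} (2018), 945--967.

\bibitem{Popescu} G.~Popescu, \emph{Von Neumann inequality for $(B({\mathcal H})^{n})_{1}$}, Math. Scand. \textbf{68} (1991), 292--304.

\bibitem{Ran} N.~Randrianantoanina, \emph{Hilbert transform associated with finite maximal subdiagonal algebras}, J. Austral. Math. Soc. Ser. A \textbf{65} (1998), 388--404.

\bibitem{RX} \'E.~Ricard and Q.~Xu, \emph{Khintchine type inequalities for reduced free products and applications}, J. Reine Angew. Math. \textbf{599} (2006), 27--59.

\bibitem{Riesz} M.~Riesz, \emph{Sur les fonctions conjugu\'ees}, Math. Z. \textbf{27} (1928), 218--244.

\bibitem{dlS} M.~de la Salle, \emph{Strong Haagerup inequalities with operator coefficients}, J. Funct. Anal. \textbf{257} (2009), 3968--4002.

\bibitem{SSS} G.~Salomon, O.M.~Shalit and E.~Shamovich, \emph{Algebras of bounded noncommutative analytic functions on subvarieties of the noncommutative unit ball}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8639--8690.

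\bibitem{Simon} I.~Simon, \emph{Piecewise testable events}, in: Automata Theory and Formal Languages, Lecture Notes in Comput. Sci. \textbf{33}, Springer, 1975, 214--222.

\bibitem{Voiculescu} D.-V.~Voiculescu, \emph{Free analysis questions II: the Grassmannian completion and the series expansions at the origin}, J. Reine Angew. Math. \textbf{645} (2010), 155--236.

\end{thebibliography}

\end{document}
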